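# ON THE KERNELS OF GENERALIZED FOURIER TRANSFORMS FOR ARBITRARY $L$-FUNCTIONS

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Fourier transform that Braverman, Kazhdan and Ngô attach to a reductive $p$-adic group $G$ and a representation $\rho$ of its $L$-group is convolution with an invariant distribution. This distribution is expected to be a locally integrable function, smooth on a dense open set. We treat this question for all tame groups with $p$ odd and prime to the order of the Weyl group, using Langlands parameters compatible with Yu's construction. For every $\rho$, the kernel is smooth outside an explicit proper subvariety. Local integrability is false in general, and fails for the Rankin–Selberg product on $GL(2)\times GL(2)$. It holds for all sufficiently large $\rho$, provided tempered representations have tempered parameters.

## Introduction

Braverman and Kazhdan [BK], and then Ngô [N], proposed to extend the method of Godement and Jacquet [GJ] to every pair $(G,\rho)$. The local ingredient of their proposal is an invariant distribution $\Phi_\rho$ which acts on each irreducible representation $\pi$ by $\gamma(s,\pi,\rho,\psi)$. For the standard representation of $GL_n$ it is $\psi(\operatorname{tr}g)$ times a power of $|\det g|$. In general it is expected to be represented by a locally integrable function which is smooth on the generic locus. See [LN] and the introduction of [Lu].

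So far the kernel has been understood through explicit formulas. These exist for tori [N], and for $SL_2$ and $GL_2$ by work of Luo and Ngô [LN]. For standard $L$-functions of classical groups, Shahidi [Sh] matched the Braverman–Kazhdan transform with the normalized intertwining operator of the doubling method, and Jiang, Luo and Zhang [JLZ] computed the kernel for symplectic groups. For general $(G,\rho)$, the spectral constructions of L. Lafforgue [La] and Getz et al. [G+] define the transform through the Plancherel formula. The resulting integral for the kernel runs over representations of unbounded depth, so it defines only a distribution.

The main result of this paper is that **for every $\rho$, the kernel is a locally constant function on a Zariski dense open subset of $G(F)$** (Theorem 1.5). The excluded set is given explicitly in terms of the coroots and the weights of $\rho$. Outside it, only representations of bounded depth contribute to the kernel near a given point. All types of groups are covered, including the exceptional ones.

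The other half of the expectation needs correction. For the tensor product on $GL_2\times GL_2$, the kernel is **not locally integrable**, even on the regular semisimple set (Theorem 1.6). On the other hand, it **is locally integrable when $\rho$ is large** (Theorem 1.7). For a split group with almost simple derived group and abelianization $\mathbb G_m$, this covers all but finitely many irreducible $\rho$. We also compare $\Phi_\rho$ with Ngô's Hankel kernel on a split torus, a comparison raised in [Sh] for the doubling method (Proposition 6.1).

The $\gamma$-factors depend on a Langlands parametrization. We require it to be compatible with Yu's construction, in the sense of condition (H) of Section 1. Such parametrizations exist for all the groups considered here. Theorem 1.7 also assumes that tempered representations have tempered parameters. We do not prove (H) for the Fargues–Scholze parametrization, and we do not treat stability of $\Phi_\rho$ or the global Poisson formula.

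The proof of the main result is a cancellation argument among Bernstein components. Section 2 writes a Fourier coefficient of $\Phi_\rho$ at a regular element $\delta$ as its value on a test function. Section 3 shows that the types meeting a test function of high frequency all pass through one twisted Levi subgroup $L$. In Section 4 we twist these types by a character $\chi$ of $L$. This permutes the relevant components, and multiplies each contribution by the same number $\chi(h\delta^{-1})$, for an explicit element $h$. The sum therefore vanishes unless that number is $1$ (Section 5). Section 6 contains the counterexample, and Section 7 treats local integrability.

The intertwining argument of Section 3 follows Adler [A], Yu [Y] and Kim–Murnaghan [KM]. The calculation of $\varepsilon$-factors is a form of Deligne's stability theorem [D]. The element $h$ is given by the Horn–Kapranov uniformization [Kap].

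## 1. $\gamma$-distributions

Let $F$ be a finite extension of $\mathbb Q_p$, with $p$ odd and residue field of order $q$. Let $v$ be its normalized valuation, extended to $\overline F$. Fix an additive character $\psi$ which is trivial on the maximal ideal $\mathfrak p$ and nontrivial on $O_F$.

Let $G$ be a connected reductive group over $F$, split by a tame Galois extension $E_0$. **We assume that $p$ does not divide the order of the Weyl group $W$.** All maximal tori are then tame. Put ${}^LG=\hat G\rtimes\operatorname{Gal}(E_0/F)$. As in [BK, N], fix a character $c:G\to\mathbb G_m$ and an algebraic representation $\rho$ of ${}^LG$ with $\rho(\hat c(t))=t$. For a maximal torus $T$, the weights of $\rho$ form a Galois stable multiset in $X_*(T)$. Weights are always counted with multiplicity.

We write $\mathcal B(G)$ for the enlarged building, and $G_{y,t}$, $\mathfrak g_{y,t}$, $\mathfrak g^*_{y,t}$ for the Moy–Prasad filtrations. Thus $\mathfrak g^*_{y,-n}$ is the annihilator of $\mathfrak g_{y,n+}$ under $\psi$. For a twisted Levi subgroup $L$, we regard $\mathcal B(L)$ as a subset of $\mathcal B(G)$, and put
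$$\mathfrak z_L^*=\operatorname{Lie}(L_{ab})^*=(\mathfrak l^*)^L\subset\mathfrak g^*.$$

Fix $k_0\ge2v(p)$ so large that, in depth at least $k_0$, the exponential identifies the Lie algebra and group filtrations of all twisted Levi subgroups and their abelianizations. Suppose $Y\in\mathfrak g^*_{y,-r}$, $n\ge k_0$ and $2n>r+k_0$. Then
$$\psi_Y(\exp Z)=\psi(\langle Y,Z\rangle)$$
is a character of $G_{y,n+}$, and it depends only on $Y+\mathfrak g^*_{y,-n}$.

**Types.** A *datum* $\Sigma$ in the sense of Kim and Yu consists of:

- twisted Levi subgroups $G^0\subsetneq\dots\subsetneq G^d=G$;
- a Levi subgroup $M^0$ of $G^0$, a depth zero supercuspidal representation $\sigma^0$ of $M^0(F)$, and a suitable point $y\in\mathcal B(M^0)$;
- generic characters $\phi_j$ of $G^j(F)$, of increasing positive depths $r_j$, except that $\phi_d$ may be trivial.

Changing $\sigma^0$ by a depth zero character, we may take $\phi_j$ to come from $G^j_{ab}(F)$. Let $r(\Sigma)$ be the largest of the depths, or $0$ if there is none. If $r_j\ge k_0$, choose $Y_j\in\mathfrak z^*_{G^j}$ with $\phi_j(\exp Z)=\psi(\langle Y_j,Z\rangle)$ in depth at least $k_0$. Otherwise put $Y_j=0$. In the first case, genericity gives
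$$v(\langle\alpha^\vee,Y_j\rangle)=-r_j\quad\text{for the roots $\alpha$ of $G^{j+1}$ outside $G^j$.}\tag{1.1}$$

We use the following results of [Y, KY, F1, F2] and [AFMO].

**(1.2) Facts.**

(a) *The datum determines a Levi subgroup $M$ of $G$ and an irreducible supercuspidal representation $\sigma(\Sigma)=\text{c-Ind}_{\widetilde K_M}^{M(F)}\widetilde\lambda$. Every supercuspidal pair arises in this way. The datum also determines a type $(K,\lambda)$ for the Bernstein component of this pair, which covers a type $(K_M,\lambda_M)$ for $M$. The representations in this component have depth $r(\Sigma)$.*

(b) *One has $K=K^0G^1_{y,r_0/2}\cdots G^d_{y,r_{d-1}/2}$, where $K^0\subset G^0(F)$ fixes $y$. If $n\ge k_0$ and $2n>r(\Sigma)+k_0$, then $\lambda$ is a multiple of $\psi_{Y_0+\dots+Y_d}$ on $G_{y,n+}$.*

(c) *There is a support preserving isomorphism from the Hecke algebra of a depth zero type $(K^0,\lambda^0)$ of $G^0(F)$ onto that of $(K,\lambda)$.*

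**Parameters.** A *parametrization* attaches a semisimple parameter $\varphi_\sigma:W_F\to{}^LM$ to each supercuspidal pair $(M,\sigma)$. It is compatible with conjugation and unramified twists, and is given by class field theory when $M$ is a split torus. The parameter $\varphi_\pi$ of an irreducible representation is that of its cuspidal support.

For a character $\phi$ of $G^0_{ab}(F)$, let $a_\phi:W_F\to Z(\hat G^0)^\circ$ be a cocycle attached to it by the Langlands correspondence for tori. We assume the following throughout.

> **(H)** For every datum $\Sigma$ one has $\varphi_{\sigma(\Sigma)}=a_{\phi_0\cdots\phi_d}\cdot\varphi^0$. Here $\varphi^0$ is a tame parameter which normalizes $\hat G^0$ and induces the Galois action on its center. The same $\varphi^0$ serves when some $\phi_j$ is multiplied by a character of $G^j_{ab}(F)$ of depth less than $r_j$.

This is Kaletha's recipe for reduction to depth zero [K1, K2, FKS]; see also [DF]. One takes $\varphi^0=j\circ\varphi_{\sigma^0}$, where $j:{}^LM^0\to{}^LM$ is a tame $L$-embedding depending only on the leading terms of the generic characters. The result is well defined by the equivalence theorem of Hakim and Murnaghan [HM, K1].

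In depth zero one may use any tame parametrization compatible with twisting, for example that of Fargues and Scholze [FS, CF]. So parametrizations satisfying (H) exist for all our groups. For $GL_n$ the recipe gives the usual correspondence [OT].

In Theorem 1.7 only, we also assume the following, which is a theorem for $GL_n$.

> **(T)** If $\pi$ is tempered, then $\rho\circ\varphi_\pi$ is the semisimplification of a tempered Weil–Deligne representation.

**The kernel.** For $\operatorname{Re}(s)\ll0$, expand
$$\gamma(\tfrac12+s,\rho\circ\varphi_\pi,\psi)=\sum_{j\in\mathbb Z}\gamma_j(\pi)q^{js}.$$
Each $\gamma_j$ is a regular function on the Bernstein variety, and so defines an element $z_j$ of the Bernstein center [B]. Since $\gamma_j(\pi\otimes|c|^t)=q^{jt}\gamma_j(\pi)$, the distribution $z_j$ is supported on $v(c(g))=-j$. For $f$ in the Hecke algebra $\mathcal H=C_c^\infty(G(F))$, put
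$$\Phi_\rho(f)=\sum_j(z_j*f)(1)=\sum_j\int\gamma_j(\pi)\operatorname{tr}\pi(f)\,d\mu(\pi),\tag{1.3}$$
where $d\mu$ is the Plancherel measure [W]. If $f$ is supported on $v(c(g))=j$, only the $j$-th term occurs.

This is the Braverman–Kazhdan kernel in its unitary normalization. For the standard representation of $GL_n$ it is a constant times $\psi(\operatorname{tr}g)|\det g|^{n/2}$. Let $\Phi_\rho^{\le R}$ be the part of (1.3) coming from representations of depth at most $R$.

Let $\delta\in G(F)$ be regular semisimple, with connected centralizer $T$. Let $\kappa\in X_*(T)$ be the sum of the weights of $\rho$. For $X\in\mathfrak t^*$, let $S_X\subset T$ be the $F$-subtorus generated by the weights and coroots $\nu$ with $\langle\nu,X\rangle=0$. Put
$$h(X)=\prod_{\langle\mu,X\rangle\ne0}\mu(\langle\mu,X\rangle)\in T(F),\tag{1.4}$$
where $\mu$ runs over the weights. We call a nonzero $X$ *critical for $\delta$* if
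$$\kappa\in X_*(S_X)\qquad\text{and}\qquad\delta\in h(X)S_X .$$

**(1.5) Theorem.** *Suppose that no $X\in\mathfrak t^*$ is critical for $\delta$. Then $\Phi_\rho$ is a constant function on a neighborhood of $\delta$, and it equals $\Phi_\rho^{\le R}$ there for all large $R$.*

*The elements admitting a critical $X$ lie in a proper closed subvariety of $G$. In particular, $\Phi_\rho$ is a locally constant function on a Zariski dense open subset of $G(F)$.*

For the standard representation of $GL_n$, and for symmetric powers in semisimple rank one, no regular element admits a critical $X$. In general there are singularities on the regular set.

**(1.6) Theorem.** *Let $G=\{(g,g')\in GL_2\times GL_2:\det g=\det g'\}$, and let $\rho$ be the tensor product of the standard representations. Then $\Phi_\rho$ is not represented by an integrable function on any neighborhood of the regular element $(\operatorname{diag}(1,-1),\operatorname{diag}(-1,1))$.*

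Let $w(\rho)$ be the least number of weights of $\rho$ lying outside a linear hyperplane of $X_*(T)\otimes\mathbb Q$.

**(1.7) Theorem.** *Assume (T). If $w(\rho)>2\dim G$, then $\Phi_\rho$ is a locally integrable function on $G(F)$.*

*If $G$ is split, $G_{der}$ is almost simple and $c$ identifies $G_{ab}$ with $\mathbb G_m$, then this inequality holds for all but finitely many irreducible $\rho$.*

## 2. Fourier coefficients at a regular element

Fix $\delta$ and $T$ as above, and a point $x\in\mathcal B(T)$. Write $\mathfrak g=\mathfrak t\oplus\mathfrak t^\perp$. The map
$$(Z,H)\longmapsto\exp(Z)\,\delta\exp(H)\exp(-Z),\qquad Z\in\mathfrak t^\perp,\ H\in\mathfrak t,$$
is a chart at $\delta$. Restrict it to a box $\Lambda\times\mathfrak t_{k_1}$ so small that the Haar measure is a multiple of $dZ\,dH$.

In this chart an invariant distribution $\mathcal D$ is independent of $Z$, by Harish-Chandra's submersion principle [HC]. It is therefore given by a generalized function $\mathcal D_T(H)$. For $k\ge k_1$ and $X\in\mathfrak t^*$, put
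$$\widehat{\mathcal D}(k,X)=\operatorname{vol}(\mathfrak t_k)^{-1}\int_{\mathfrak t_k}\mathcal D_T(H)\,\psi(-\langle X,H\rangle)\,dH.\tag{2.1}$$
If, for one $k$, these coefficients vanish for all $X$ outside a compact set, then $\mathcal D$ is locally constant near $\delta$. If $\mathcal D$ is integrable near $\delta$, then they are bounded in $X$ for each large $k$.

Suppose $X\in\mathfrak t^*_{-r}$, $n\ge k\ge k_0$ and $2n>r+k_0$. The character $\psi_X$ of $G_{x,n+}$ is invariant under $T_k$. It extends to $T_kG_{x,n+}$ by $\exp H\mapsto\psi(\langle X,H\rangle)$. Let $e\in\mathcal H$ be the idempotent of this extension, and let $[\delta]$ be the Dirac measure at $\delta$.

**(2.2) Lemma.** *For each $k\ge\max(k_0,k_1)$ there is a constant $C$ such that*
$$\widehat{\mathcal D}(k,X)=\mathcal D([\delta]*e)$$
*whenever $n\ge C$ and $2n\ge r+C$.*

**Proof.** Write the elements of $\delta T_kG_{x,n+}$ as $\delta\exp(H')\exp(Z')$, with $H'\in\mathfrak t_k$ and $Z'\in\mathfrak t^\perp_{x,n+}$. Then $[\delta]*e$ is $\psi(-\langle X,H'\rangle)$ times the uniform probability measure in $(H',Z')$.

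The directions $\mathfrak t^\perp$ are tangent to the conjugacy class of $\delta\exp H'$. Hence the coordinate $H$ of the chart is $H'+Q(H',Z')$, where $Q$ is analytic and vanishes to second order along $Z'=0$. For large $C$ and fixed $Z'$, the map $H'\mapsto H$ is therefore a measure preserving bijection of $\mathfrak t_k$, and $\psi(\langle X,Q\rangle)=1$. The lemma follows. ∎

## 3. Types in a given direction

We begin with a normal form.

**(3.1) Lemma.** *Let $L$ be a twisted Levi subgroup, $y\in\mathcal B(L)$, $Y\in\mathfrak z_L^*$ and $N\ge k_0$. Suppose that $v(\langle\alpha^\vee,Y\rangle)\le-n-N$ for all roots $\alpha$ outside $L$. Then each element of $Y+\mathfrak g^*_{y,-n}$ is conjugate under $G_{y,N}$ to an element of $Y+\mathfrak l^*_{y,-n}$.*

**Proof.** Let $\xi\in Y+\mathfrak g^*_{y,-n}$. Suppose that its component $\xi^\perp$ complementary to $\mathfrak l^*$ has depth at least $-n+j$, where $j\ge0$.

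Over a tame splitting field, the map $Z\mapsto\operatorname{ad}^*(Z)Y$ shifts depth on the root space of $\alpha$ by $v(\langle\alpha^\vee,Y\rangle)$. So the unique $Z\in\mathfrak l^\perp$ with $\operatorname{ad}^*(Z)Y=-\xi^\perp$ lies in $\mathfrak g_{y,N+j}$. Now
$$\operatorname{Ad}^*(\exp Z)\xi=\xi-\xi^\perp+\sum_{i\ge1}\operatorname{ad}^*(Z)^i\Big(\frac{\xi-Y}{i!}-\frac{\xi^\perp}{(i+1)!}\Big).$$
Since $N\ge2v(p)$, the sum has depth at least $-n+j+N/2$. Repeat this step and pass to the limit. ∎

Fix $X_0\in\mathfrak t^*_0\smallsetminus\mathfrak t^*_1$. Its centralizer is a twisted Levi subgroup $L\supset T$. Choose $\ell\ge1$ which bounds $v(\langle\nu,X_0\rangle)$ for all weights and coroots $\nu$ with $\langle\nu,X_0\rangle\ne0$.

For $u\in F^\times$ and $b>0$, put
$$r=-v(u),\qquad n=r-b,\qquad n_1=n+(\dim G+1)k_0,\qquad N=r-\ell-n_1 .\tag{3.2}$$
Thus $N$ is independent of $r$ and tends to infinity with $b$. **We always take $b$ large first, and then $r$ large in terms of $b$.**

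**(3.3) Lemma.** *Let $n\le n'\le n_1$ and $x'\in\mathcal B(L)$. Let $L'$ be a twisted Levi subgroup and $y\in\mathcal B(L')$. Let $Y\in(\mathfrak z^*_{L'})_{-r}$ satisfy $v(\langle\alpha^\vee,Y\rangle)\le-n'-N'$ for all roots outside $L'$, where $N'\ge k_0$.*

*Suppose that $g$ intertwines the character $\psi_Y$ of $G_{y,n'+}$ with the character $\psi_{uX_0}$ of $G_{x',n'+}$. Then $g\in G_{x',N}\,g'\,G_{y,N'}$ for some $g'\in G(F)$ with*
$$g'L'g'^{-1}=L,\qquad\operatorname{Ad}^*(g')Y\in uX_0+(\mathfrak z_L^*)_{-n'}.$$

**Proof.** By duality of lattices, the cosets $uX_0+\mathfrak g^*_{x',-n'}$ and $\operatorname{Ad}^*(g)(Y+\mathfrak g^*_{y,-n'})$ meet. Applying Lemma 3.1 on both sides, we find $g'$ in the stated double coset and an element
$$\xi=uX_0+\eta=\operatorname{Ad}^*(g')(Y+\eta'),\qquad\eta\in\mathfrak l^*_{x',-n'},\quad\eta'\in\mathfrak l'^*_{y,-n'}.$$

Over $\overline F$, choose a maximal torus of $L$ fixing the semisimple part $\eta_s$. Since $\eta$ has depth at least $-n'$, we have $v(\langle\alpha^\vee,\eta_s\rangle)\ge-n'$ for all roots $\alpha$ [AD]. So the roots of $L$ are exactly those with $v(\langle\alpha^\vee,\xi_s\rangle)\ge-n'$.

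This describes $L$ in terms of $\xi$ alone, because the maximal tori fixing $\xi_s$ are conjugate under the centralizer of $\xi_s$, which lies in $L$. The same description applies to $g'L'g'^{-1}$. Hence $g'L'g'^{-1}=L$.

Finally, project the two expressions for $\xi$ to $\mathfrak z_L^*$. This projection respects the filtrations, since $p\nmid|W|$. ∎

Call a datum $\Sigma$ *adapted* if, for some $i$,
$$G^i=L,\qquad r_j\le n_1\ \ (j<i),\qquad r_i\ge r-\ell,\qquad Y_i+\dots+Y_d\in uX_0+(\mathfrak z_L^*)_{-n_1}.\tag{3.4}$$
By (1.2)(b), the type of an adapted datum is a multiple of $\psi_{uX_0}$ on $G_{y,n_1+}$, and $K\subset L(F)_y\,G_{y,N}$.

Take $X\in u(X_0+\mathfrak t_b^*)$, and form the idempotent $e$ of Section 2 with $n$ as in (3.2). On $G_{x,n+}$ its character is $\psi_{uX_0}$. Write $e_\lambda$ for the idempotent of a type, and $e_{\mathfrak s}$ for the projector onto a Bernstein component $\mathfrak s$.

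**(3.5) Proposition.**

(a) *If $e_{\mathfrak s}*e\ne0$, then $\mathfrak s$ comes from an adapted datum.*

(b) *Let $\lambda$ and $\lambda'$ be types of adapted data, with points $y$ and $y'$. The functions in $e\mathcal He_\lambda$ are supported on $G_{x,N}L(F)G_{y,N}$, and those in $e_{\lambda'}\mathcal He_\lambda$ are supported on $G_{y',N}L(F)G_{y,N}$.*

**Proof.** (a) Take any datum for $\mathfrak s$. Then $e\mathcal He_\lambda\ne0$. Also $r(\Sigma)\le r$, because some representation in $\mathfrak s$ has a vector fixed by $G_{x,r+}$.

There are at most $\dim G$ depths $r_j$. So there is $n'\in[n,n_1]$ such that none of them lies in $(n',n'+k_0)$. Let $i$ be the least index with $r_i>n'$, and put $L'=G^i$ and $Y=Y_i+\dots+Y_d$. If there is no such index, put $L'=G$ and $Y=0$.

By (1.1) and (1.2)(b), Lemma 3.3 applies with $N'=k_0$ to any $g$ in the support of a nonzero element of $e\mathcal He_\lambda$. Its conclusion excludes $Y=0$. Conjugate the datum by $g'$. Then all the conditions in (3.4) are clear except $r_i\ge r-\ell$. If $i<d$, this follows from (1.1) by evaluating $Y$ on a coroot of $G^{i+1}$ outside $L$. If $i=d$, it follows from $X_0\notin\mathfrak t_1^*$.

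(b) Apply Lemma 3.3 with $L'=L$, $Y=uX_0$, $n'=n_1$ and $N'=N$. The element $g'$ normalizes $L$ and fixes $X_0$ modulo $(\mathfrak z_L^*)_{r-n_1}$. The group $N_G(L)/L$ is finite, and its nontrivial elements move $X_0$. So $g'\in L(F)$ once $b$ is large. ∎

## 4. Twisting by characters of $L$

Fix $m\ge k_0$, and let $\chi$ be a character of $L_{ab}(F)$ which is trivial on $L_{ab}(F)_m$. We take $k\ge m$ in the definition of $e$, and we take $b$ large in terms of $m$ and $\delta$. None of the bounds below depends otherwise on $\chi$.

For an adapted datum $\Sigma$, let $\Sigma^\chi$ be obtained by replacing $\phi_i$ with $\phi_i\chi$. It is again adapted, and has the same depth. Write $h=h(uX_0)$.

**(4.1) Proposition.** *For every adapted datum $\Sigma$,*
$$\gamma(s,\rho\circ\varphi_{\sigma(\Sigma^\chi)},\psi)=\chi(h)^{-1}\,\gamma(s,\rho\circ\varphi_{\sigma(\Sigma)},\psi).$$

**Proof.** Decompose $V=\rho\circ\varphi_{\sigma(\Sigma)}$ into weight spaces $V_\nu$ for $Z(\hat L)^\circ$, where $\nu\in X_*(L_{ab})$. By (H), $W_F$ permutes these spaces through its natural action. So $V=\bigoplus\operatorname{Ind}_{F_\nu}^FV_\nu$, where the sum is over Galois orbits and $F_\nu$ is the field of definition of $\nu$. Again by (H), passing to $\Sigma^\chi$ twists $V_\nu$ by $\chi\circ N_{F_\nu/F}\circ\nu$.

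We impose on $\chi$ the following condition, **which is in force from here on and is part of the hypothesis of the proposition**:
$$\chi\ \text{ factors through }\ \overline T(F),\qquad\text{where }\ \overline T=T/S_{X_0}.\tag{4.2}$$
Note that $\overline T$ is a quotient of $L_{ab}$. Under (4.2), the twist is trivial when $\langle\nu,X_0\rangle=0$.

Suppose that $\langle\nu,X_0\rangle\ne0$. Wild inertia acts through a torus, and the tame quotient of the Weil group is metacyclic. By Clifford theory, $V_\nu$ is a sum of representations induced from characters $\omega$ of tame extensions $E/F_\nu$.

The characters $\phi_j$ with $j<i$ have depth at most $n_1$. So (H) and (3.4) give
$$\omega(1+w)=\psi_E(\langle\nu,uX_0\rangle w)\qquad(v(w)>n_1),$$
where $\psi_E=\psi\circ\operatorname{tr}_{E/F}$. Thus $\omega$ has depth $r_\omega=-v(\langle\nu,uX_0\rangle)\ge r-\ell$, and its $\gamma$-factor is its $\varepsilon$-factor.

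Choose $y_\omega$ with $\omega(1+w)=\psi_E(y_\omega w)$ for $v(w)>r_\omega/2$. Then $y_\omega/\langle\nu,uX_0\rangle$ is congruent to $1$ in depth $r_\omega-n_1\ge N\ge m$. For a character $\chi'$ of depth less than $r_\omega/2$, one has [BH, 23.8]
$$\varepsilon(s,\omega\chi',\psi_E)=\chi'(y_\omega)^{-1}\varepsilon(s,\omega,\psi_E).\tag{4.3}$$
Hence the $\gamma$-factor of $\operatorname{Ind}_E^F\omega$ is multiplied by $\chi\big(N_{E/F}\,\nu(\langle\nu,uX_0\rangle)\big)^{-1}$. The product of these numbers over all summands is $\chi(h)^{-1}$. ∎

We now twist the Hecke algebras.

**(4.4) Lemma.** *For $x',y\in\mathcal B(L)$, the formula $\widetilde\chi(g_1lg_2)=\chi(l)$, with $g_1\in G_{x',m}$, $l\in L(F)$ and $g_2\in G_{y,m}$, defines a function on $G_{x',m}L(F)G_{y,m}$.*

**Proof.** It is enough to show that $\chi(l)=1$ when $l\in L(F)\cap G_{x',m}G_{y',m}$ and $y'\in\mathcal B(L)$. Write $gl=g'$, with $g\in G_{x',m}$ and $g'\in G_{y',m}$.

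Over a tame splitting field, choose opposite parabolic subgroups with Levi factor $L$. Let $g_L$ and $g'_L$ be the $L$-components in the Iwahori factorizations of $g$ and $g'$. Uniqueness of factorization in the big cell gives $g_Ll=g'_L$. So the image of $l$ in $L_{ab}$ has depth at least $m$. ∎

The function $\widetilde\chi$ restricts to a character of $K$. Multiplying $\phi_i$ by $\chi$ does not change the Heisenberg–Weil representations in Yu's construction. So the type of $\Sigma^\chi$ is $\lambda^\chi=\lambda\otimes\widetilde\chi$, and $e_{\lambda^\chi}=\widetilde\chi^{-1}e_\lambda$. In the same way, $\sigma(\Sigma^\chi)$ is induced from $\widetilde\lambda\otimes\widetilde\chi$.

The support of $e$ lies in $G_{x,m}$, where $\widetilde\chi=1$. By Proposition 3.5(b), the rule $\beta(f)=\widetilde\chi^{-1}f$ therefore defines linear bijections
$$\beta:e\mathcal He_\lambda\to e\mathcal He_{\lambda^\chi},\qquad\beta:e_{\lambda'}\mathcal He_\lambda\to e_{\lambda'^\chi}\mathcal He_{\lambda^\chi}.\tag{4.5}$$
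Put $\mathcal A_\lambda=e_\lambda\mathcal He_\lambda$ and $\mathcal N_\lambda=e\mathcal He_\lambda$.

**(4.6) Proposition.** *Let $f\in\mathcal N_\lambda$ and $a\in\mathcal A_\lambda$, and let $z$ be one of the $z_j$. Then:*

(a) *$\beta:\mathcal A_\lambda\to\mathcal A_{\lambda^\chi}$ is an isomorphism of algebras, and $\beta(f*a)=\beta(f)*\beta(a)$;*

(b) *$\beta(e*[\delta]*f)=\chi(\delta)^{-1}\,e*[\delta]*\beta(f)$;*

(c) *$\beta(z*e_\lambda)=\chi(h)\,z*e_{\lambda^\chi}$.*

**Proof.** (a) Up to conjugacy there are finitely many triples $(G^0,K^0,\lambda^0)$, and their Hecke algebras are finitely generated [B]. By (1.2)(c), there is a constant $B$, depending only on $G$, with the following property. The algebra $\mathcal A_\lambda$ is generated by functions supported on double cosets $KlK$, where $l\in G^0(F)$ and $l^{-1}G_{y,t+B}\,l\subset G_{y,t}$ for all $t>0$. We take $N\ge m+B$.

Let $a$ be such a generator. Let $g_1$ lie in the support of $f$, and $g_2$ in that of $a$. Then
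$$g_1\in G_{x,N}\,l_1\,G_{y,N},\qquad g_2\in G_{y,N}\,l_2\,G_{y,N},$$
where $l_1,l_2\in L(F)$ and $l_2^{-1}G_{y,N}\,l_2\subset G_{y,m}$. Hence $g_1g_2\in G_{x,m}\,l_1l_2\,G_{y,m}$, and $\widetilde\chi(g_1g_2)=\widetilde\chi(g_1)\widetilde\chi(g_2)$. This proves that $\beta(f*a)=\beta(f)*\beta(a)$ when $a$ is a generator.

The same argument applies to $f\in\mathcal A_\lambda$. By Proposition 3.5(b), the product $f*a$ again satisfies the support condition with the same $N$. So we may iterate, and (a) follows by induction on the length of a word in the generators.

(b) Take $N$ so large that $\delta G_{x,N}\delta^{-1}\subset G_{x,m}$. Then $\widetilde\chi(g_0\delta g)=\chi(\delta)\widetilde\chi(g)$ for $g_0$ in the support of $e$ and $g$ in that of $f$.

(c) By (a), $\beta$ induces a bijection $\pi\mapsto\pi^\chi$ between the irreducible representations of the two components. We determine its effect on cuspidal supports.

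Let $P=MU$ be a parabolic subgroup with Levi factor $M$. By the theory of covers [BuK, §7], there is a homomorphism $t_P$ from the Hecke algebra of $\lambda_M$ to that of $\lambda$, and restriction along $t_P$ corresponds to the Jacquet functor. It is determined by its effect on functions supported on $K_MgK_M$, with $g\in M(F)$ positive. Such a function goes to the function supported on $KgK$ with the same value at $g$, up to a modulus factor.

This description commutes with multiplication by $\widetilde\chi^{\pm1}$. So $t_P$ intertwines the twisting isomorphisms for $M$ and for $G$. On $M$, the Hecke algebra is supported on $\widetilde K_M$, where $\widetilde\chi$ is a character. There the twisting isomorphism carries $\text{c-Ind}\,\widetilde\lambda$ to $\text{c-Ind}(\widetilde\lambda\otimes\widetilde\chi)$.

After an unramified twist of $\sigma^0$, which does not change $\lambda$, we may suppose that $\pi$ has cuspidal support $\sigma(\Sigma)$. Then $\pi^\chi$ has cuspidal support $\sigma(\Sigma^\chi)$. Proposition 4.1 gives $z(\pi)=\chi(h)z(\pi^\chi)$. So the two sides of (c) act in the same way on every irreducible representation, and they are therefore equal. ∎

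## 5. Generic smoothness

**(5.1) Proposition.** *Keep the notation of Sections 3 and 4. Suppose that $\chi$ satisfies (4.2) and that $\chi(\delta)\ne\chi(h)$. Then for every $R\le\infty$,*
$$\widehat{\Phi_\rho^{\le R}}(k,X)=0\qquad\text{for all }X\in u(X_0+\mathfrak t^*_b).$$

**Proof.** Let $z=z_j$ with $j=v(c(\delta))$. Let $\tau(f)=f(1)$, which is a trace on $\mathcal H$. By Lemma 2.2 and (1.3), the coefficient in question equals
$$\sum_{\mathfrak s\in\mathfrak S}I(\mathfrak s),\qquad I(\mathfrak s)=\tau(z*[\delta]*e_{\mathfrak s}*e).$$
Here $\mathfrak S$ is the finite set of components of depth at most $R$ with $e_{\mathfrak s}*e\ne0$.

By Proposition 3.5(a), we may choose an adapted datum for each $\mathfrak s\in\mathfrak S$. Let $\lambda$ be its type, and let $\mathfrak s^\chi$ be the component of $\lambda^\chi$. The first bijection in (4.5) shows that $\mathfrak s^\chi\in\mathfrak S$. Two types belong to the same component exactly when $e_{\lambda'}\mathcal He_\lambda\ne0$. So the second bijection shows that $\mathfrak s\mapsto\mathfrak s^\chi$ is injective. It is thus a permutation of $\mathfrak S$.

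Since $e_{\mathfrak s}\mathcal H=\mathcal He_\lambda\mathcal H$, we can write
$$e_{\mathfrak s}*e=\sum_if_i*f_i',\qquad f_i\in e\mathcal He_\lambda,\quad f_i'\in e_\lambda\mathcal He .$$
Then $\mathcal N_\lambda$ is a finitely generated projective right $\mathcal A_\lambda$-module, with dual bases $(f_i)$ and $(f_i')$. Consider its endomorphism
$$\mathcal E_\lambda(f)=e*[\delta]*f*(z*e_\lambda).$$
We have
$$I(\mathfrak s)=\sum_i\tau\big(f_i'*\mathcal E_\lambda(f_i)\big).$$
This is $\tau$ applied to the Hattori–Stallings trace of $\mathcal E_\lambda$. In particular, it is independent of the choice of dual bases.

By Proposition 4.6, the map $\beta$ is an isomorphism from the pair $(\mathcal A_\lambda,\mathcal N_\lambda)$ onto $(\mathcal A_{\lambda^\chi},\mathcal N_{\lambda^\chi})$, and
$$\beta\circ\mathcal E_\lambda=\chi(h\delta^{-1})\,\mathcal E_{\lambda^\chi}\circ\beta .$$
Also $\tau\circ\beta=\tau$, since $\widetilde\chi(1)=1$. Hence
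$$I(\mathfrak s)=\chi(h\delta^{-1})\,I(\mathfrak s^\chi).$$
Summing over $\mathfrak S$, we find that the coefficient equals itself times $\chi(h\delta^{-1})\ne1$. So it vanishes. ∎

**Proof of Theorem 1.5.** Let $X_0\in\mathfrak t_0^*\smallsetminus\mathfrak t_1^*$. In $\overline T=T/S_{X_0}$ we have
$$h(uX_0)=\kappa(u)\,h(X_0).\tag{5.2}$$
If $\kappa\in X_*(S_{X_0})$, the image of $h(uX_0)\delta^{-1}$ in $\overline T(F)$ is independent of $u$. It is nontrivial, because $X_0$ is not critical. If $\kappa\notin X_*(S_{X_0})$, this image leaves every compact set as $|u|\to\infty$.

In both cases there is $m$ such that the image lies outside $\overline T(F)_m$ for all large $|u|$. For each such $u$, some character $\chi$ of $\overline T(F)/\overline T(F)_m$ then satisfies $\chi(h(uX_0))\ne\chi(\delta)$. So Proposition 5.1 applies, with $b$ depending only on $X_0$ and $\delta$.

The set $\mathfrak t_0^*\smallsetminus\mathfrak t_1^*$ is compact, so finitely many of the cosets $X_0+\mathfrak t_b^*$ cover it. Choose $k\ge k_1$ larger than all the corresponding values of $m$. Then there is a compact set $\Omega\subset\mathfrak t^*$ such that
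$$\widehat{\Phi_\rho^{\le R}}(k,X)=0\qquad(X\notin\Omega,\ R\le\infty).$$
Taking $R=\infty$ shows that $\Phi_\rho$ is constant near $\delta$.

For $X\in\Omega$, Lemma 2.2 computes the coefficients by test functions of one fixed level. These meet only components of bounded depth. So for large $R$ all the coefficients of $\Phi_\rho-\Phi_\rho^{\le R}$ vanish, and the two distributions agree on a fixed neighborhood of $\delta$.

It remains to locate the elements admitting a critical $X$. We work over $\overline F$. Only finitely many subtori $S$ occur as $S_X$. Fix one with $\kappa\in X_*(S)$. The nonzero $X$ with $S_X=S$ form an open cone in $\operatorname{Lie}(T/S)^*$. On this cone $h$ induces a morphism to $T/S$, which is constant on lines by (5.2). Its image therefore has dimension less than $\dim T/S$.

The inverse images in $T$ of the closures of these images form a proper, closed, $W$-stable subset. It is contained in the zero set of a nonzero invariant regular function on $G$. ∎

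## 6. Comparison with the Hankel kernel

Suppose that $T$ is split. Let $\Phi_\rho^T$ be the distribution (1.3) for the group $T$ and the representation $\rho|_{\hat T}$. It is Ngô's Hankel kernel ([N]; see also [Sh, §3]), in the unitary normalization. We assume here that $E_0=F$, and write $D$ for the Weyl discriminant of $G$.

**(6.1) Proposition.** *Let $X_0$ be regular and let $k$ be large. For $X=uX_0$ with $|u|$ large,*
$$\widehat{\Phi_\rho}(k,X)=C\,|D(\delta)|^{-1/2}\prod_{\alpha>0}|\langle\alpha^\vee,X\rangle|\cdot\widehat{\Phi^T_\rho}(k,X),$$
*where $C>0$ depends only on $G$ and the Haar measures.*

**Proof.** Here $L=T$. By Proposition 3.5(a), the components meeting $e$ consist of principal series $\operatorname{Ind}\theta$, with $\theta$ regular and every $\theta\circ\alpha^\vee$ ramified. These representations are irreducible. Their characters on $T(F)$ are $|D|^{-1/2}\sum_w\theta^w$.

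By the product formula [W], their Plancherel density is a constant times $\prod_{\alpha>0}q^{a(\theta\circ\alpha^\vee)}$, where $a$ denotes the conductor. If $\theta$ restricts to $\psi_X$ on $T_k$, then $q^{a(\theta\circ\alpha^\vee)}=q|\langle\alpha^\vee,X\rangle|$. Now (1.3) gives the assertion, since
$$\widehat{\Phi^T_\rho}(k,X)=\int_{\theta|_{T_k}=\psi_X}\gamma_j(\theta)\,\theta(\delta)\,d\theta,\qquad j=v(c(\delta)).\qquad∎\tag{6.2}$$

So at large regular frequencies, $|D|^{1/2}\Phi_\rho$ is a fractional derivative of the Hankel kernel. Its order is the number of positive roots. This is the source of the counterexample.

**Proof of Theorem 1.6.** Write the diagonal torus as $\{(t_1,t_2;t_1',t_2'):t_1t_2=t_1't_2'\}$. The weights are the cocharacters $\mu_{ij}$, where $\mu_{ij}(x)$ has $t_i=t_j'=x$ and its other coordinates equal to $1$. The weights $\mu_{11},\mu_{22},\mu_{12}$ form a basis of $X_*(T)$, and $\mu_{21}=\mu_{11}+\mu_{22}-\mu_{12}$. The given element is
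$$\delta=\mu_{11}(-1)\,\mu_{22}(-1)\,\mu_{12}(-1).$$

Let $X_0$ be the differential of $t_1/t_1'$. It is regular, and its values on $\mu_{11},\mu_{22},\mu_{12},\mu_{21}$ are $0,0,1,-1$. Fix a large integer $k$, and let $X=uX_0$ with $|u|=q^r$ large.

Describe $\theta$ by the characters $\chi_1=\theta\circ\mu_{11}$, $\chi_2=\theta\circ\mu_{22}$ and $\omega=\theta\circ\mu_{12}$. In (6.2), the characters $\chi_1$ and $\chi_2$ run over the dual of $F^\times/(1+\mathfrak p^k)$. The character $\omega$ runs over a coset of this dual group. It has depth $r$, and we may take $y_\omega=u$.

Use (4.3) and the identity $\varepsilon(\tfrac12,\omega,\psi)\,\varepsilon(\tfrac12,\omega^{-1},\psi)=\omega(-1)$. They give
$$\gamma(\tfrac12+s,\omega,\psi)\,\gamma(\tfrac12+s,\chi_1\chi_2\omega^{-1},\psi)\,\theta(\delta)=q^{-2rs}\,(\chi_1\chi_2)(u^{-1}).$$

By Tate's formula and Mellin inversion, the integral of $\gamma(\tfrac12+s,\chi_i,\psi)\chi_i(u^{-1})$ over $\chi_i$ is a positive constant times the average of $\psi(x)|x|^{1/2-s}$ over $u^{-1}(1+\mathfrak p^k)$. This average is $q^{-r/2+rs}$.

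Multiplying the three factors, we obtain $\widehat{\Phi_\rho^T}(k,X)=C'q^{-r}$, with $C'>0$ independent of $r$. There are two positive roots, so Proposition 6.1 gives
$$\widehat{\Phi_\rho}(k,uX_0)=C''q^{r},\qquad C''>0 .$$
These coefficients are unbounded for every large $k$. By Section 2, $\Phi_\rho$ is not integrable near $\delta$. ∎

## 7. Local integrability

For large $\rho$ we show that the Plancherel integral converges absolutely in $L^1_{loc}$. We first bound the characters. For an integer $r\ge0$, put $d_r(\pi)=\max_y\dim\pi^{G_{y,r+}}$.

**(7.1) Lemma.** *For each compact set $\Omega\subset G(F)$ there is a constant $C$ such that*
$$\int_\Omega|\Theta_\pi(g)|\,dg\le C(1+r)^C\,d_r(\pi)$$
*for every irreducible unitary representation $\pi$ of depth at most $r$.*

**Proof.** By invariance, it is enough to treat a small neighborhood $\Omega$ of a semisimple element $s$.

Suppose first that $s$ is compact modulo the center. We may assume that $\Omega$ fixes a point $x_0$ of the reduced building. For regular $g\in\Omega$, put
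$$R=C_1(1+r+|v(D(g))|),\qquad K'=G_{x_0,R+},$$
with $C_1$ a large constant. Let $V$ be the space of $\pi$. For a finite convex subcomplex $\mathcal Y$ of the building, let $V_{\mathcal Y}$ be the sum of the spaces $V^{G_{y,r+}}$ over its vertices. We use three known results.

1. The character $\Theta_\pi$ is constant on $gK'$ [MS2].
2. The Schneider–Stuhler complex $\bigoplus_{\mathcal F\subset\mathcal Y}V^{G_{\mathcal F,r+}}$, indexed by the facets of $\mathcal Y$, is a resolution of $V_{\mathcal Y}$ [MS1].
3. If $\mathcal Y$ contains the ball of radius $C_2R$ about $x_0$, then $V^{K'}\subset V_{\mathcal Y}$. This follows from the stabilization theorem for the depth $r$ projector [BKV].

Choose such a $\mathcal Y$ of radius $O(R)$, stable under the stabilizer of $x_0$. By (1) and (3), $\Theta_\pi(g)$ is the average of $\operatorname{tr}(g'\,|\,V_{\mathcal Y})$ over $g'\in gK'$. By (2) and the Hopf trace formula, this trace is bounded by $d_r(\pi)$ times the number of facets of $\mathcal Y$ stable under $g'$.

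We count these facets along the orbits of the torus $T'$ centralizing $g'$. The set of elements of $T'(F)$, modulo the center, which carry a given facet into $\mathcal Y$ has volume $O(R^{\dim G})$. So the number of stable facets is $O(R^{\dim G})$ times a finite sum of orbital integrals at $g'$ of characteristic functions of facet stabilizers. These orbital integrals are $O(|D(g')|^{-1/2})$ [HC], and $|D(g')|=|D(g)|$. Therefore
$$|\Theta_\pi(g)|\ll d_r(\pi)\,\big(1+r+|v(D(g))|\big)^{\dim G}\,|D(g)|^{-1/2}.$$
This suffices, since $|D|^{-1/2-\epsilon}$ is locally integrable for small $\epsilon>0$ [HC].

For general $s$, let $P=MU$ be the parabolic subgroup whose unipotent radical is contracted by $s$. Then $s$ is compact modulo the center of $M$. A neighborhood of $s$ in $G(F)$ consists of conjugates of elements of $M(F)$ near $s$. On these elements, $\Theta_\pi$ is the character of the unnormalized Jacquet module $\pi_U$ [C].

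The module $\pi_U$ has depth at most $r$, and $d_r(\pi_U)\le d_r(\pi)$ by Jacquet's lemma. Its central exponents have absolute value at most $1$ on contracting elements, because $\pi$ has bounded matrix coefficients. So the eigenvalues in the Hopf trace formula again have absolute value at most $1$. The preceding argument therefore applies to $M$ and $\pi_U$. ∎

**(7.2) Lemma.** *Assume (T), and fix $j$ and $\epsilon>0$. For tempered $\pi$ of depth $r$,*
$$|\gamma_j(\pi)|\ll_{j,\epsilon}q^{-(1-\epsilon)w(\rho)r/2}.$$

**Proof.** Let $V$ be the tempered Weil–Deligne representation given by (T), and let $a$ be its Artin conductor. Then
$$\gamma(\tfrac12+s,V,\psi)=\varepsilon(\tfrac12,V,\psi)\,q^{-(a-\dim\rho)s}\,\frac{L(\frac12-s,V^\vee)}{L(\frac12+s,V)} .$$
The root number has absolute value $1$. Each $L$-factor has at most $\dim\rho$ inverse roots, all of absolute value at most $1$. Expanding in powers of $q^s$ gives
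$$|\gamma_j(\pi)|\ll_j(1+a)^{\dim\rho}\,q^{-a/2}.$$

It remains to bound $a$ from below when $r$ is large. Take a datum for $\pi$ and a maximal torus $T\subset G^0$. Put $Y=Y_0+\dots+Y_d\in\mathfrak t^*$. The minimum of $v(\langle\nu,Y\rangle)$ over $\nu\in X_*(T)$ is $-r$.

There is a constant $C_\rho$ such that the weights with $v(\langle\mu,Y\rangle)>-r+C_\rho$ do not span $X_*(T)\otimes\mathbb Q$. Indeed, it suffices that $C_\rho$ bound the valuation of the index of every finite index sublattice generated by weights. So at least $w(\rho)$ weights satisfy $v(\langle\mu,Y\rangle)\le-r+C_\rho$.

By (H), wild inertia acts on the space of each such weight by a character of depth $-v(\langle\mu,Y\rangle)$. Hence the Swan conductor, and so $a$, is at least $w(\rho)(r-C_\rho)$. ∎

**Proof of Theorem 1.7.** Let $\Omega$ be a compact open set on which $v(c(g))=j$. There are finitely many orbits of facets, so the Plancherel formula gives
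$$\int d_r(\pi)\,d\mu(\pi)\ll\max_y\operatorname{vol}(G_{y,r+})^{-1}\ll q^{r\dim G}.$$
Group the tempered representations according to the integer $r$ with $r-1<\operatorname{depth}\pi\le r$. Lemmas 7.1 and 7.2 give
$$\int|\gamma_j(\pi)|\,\|\Theta_\pi\|_{L^1(\Omega)}\,d\mu(\pi)\ll\sum_{r\ge0}(1+r)^C\,q^{\,r\,(\dim G-(1-\epsilon)w(\rho)/2)} .$$
If $w(\rho)>2\dim G$, the series converges for small $\epsilon$. By (1.3), $\Phi_\rho$ is then represented on $\Omega$ by the integrable function $\int\gamma_j(\pi)\Theta_\pi\,d\mu(\pi)$.

For the last assertion, let $\mu$ be the highest weight of $\rho$. Choose a root $\alpha$ for which $l=\langle\alpha,\mu\rangle$ is maximal. We claim that $w(\rho)\ge l$.

Let $X$ be a nonzero linear form on $X_*(T)\otimes\mathbb Q$. If $X$ vanishes on all coroots, it is a multiple of $c$ and vanishes on no weight. Otherwise $\langle w\alpha^\vee,X\rangle\ne0$ for some $w\in W$, because $W$ acts irreducibly on the span of the coroots. Then $X$ vanishes on at most one of the $l+1$ weights $w(\mu-i\alpha^\vee)$, $0\le i\le l$. This proves the claim. Only finitely many highest weights have $l\le2\dim G$. ∎

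**(7.3) Remark.** This section uses (H) only through the restriction of $\varphi_\pi$ to wild inertia. For the Fargues–Scholze parameter, that restriction is computed in [CF]. The proof of Theorem 1.5 needs the last sentence of (H) on the whole Weil group.
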